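\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\aj}{\operatorname{aj}}
\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\Se}{\mathsf{S}}
\newcommand{\ke}{\mathcal E}
\newcommand{\kh}{\mathcal H}
\newcommand{\kk}{\mathcal K}
\newcommand{\kl}{\mathcal L}
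\newcommand{\kn}{\mathcal N}
\newcommand{\ko}{\mathcal O}
\newcommand{\ku}{\mathcal U}
\newcommand{\kv}{\mathcal V}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title[The Kuznetsov component is not a birational invariant]{The Kuznetsov component of a cubic threefold is not a birational invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the blow-up of any smooth cubic threefold at four general points has an exceptional collection of maximal length. The Grothendieck group of its orthogonal is the intermediate Jacobian of the cubic. This orthogonal has no non-zero admissible subcategory in common with the Kuznetsov component. Up to Fourier--Mukai equivalence, it determines the cubic, but a fixed cubic gives rise to uncountably many such categories.
\end{abstract}

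\maketitle

\section{Introduction}\label{sec:intro}

Blowing up a smooth projective threefold along a point or a smooth curve enlarges its derived category by copies of the derived category of the centre \cite{Orlov}. This suggests a recipe for a birational invariant: take a semi-orthogonal decomposition which is as fine as possible, and remove the components that come from points and curves. Kuznetsov calls what is left the \emph{Griffiths component} \cite{KuzRat}, by analogy with the part of the intermediate Jacobian used by Clemens and Griffiths \cite{CG}.

The model case is a smooth cubic threefold $Y\subset\PP^4$, for which
\[
\Db(Y)=\langle\cat T_Y,\ko_Y,\ko_Y(1)\rangle .
\]
The \emph{Kuznetsov component} $\cat T_Y$ reappears in the derived categories of the Fano threefolds of degree $14$ associated with $Y$, which are birational to it \cite{KuzV14}. Bernardara, Macr\`i, Mehrotra and Stellari showed that $\cat T_Y$ determines $Y$ \cite{BMMS}. These results support the expectation that $\cat T_Y$ is the part of the derived category attached to the birational class of $Y$.

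The recipe is known to need care, because semi-orthogonal decompositions do not have the Jordan--H\"older property \cite{BGS,KuzJH}. Even a rational surface can contain a phantom \cite{Krah}, and unexpected components also arise next to derived categories of curves \cite{AK}. Such examples show that extra components may appear. They leave open the possibility that the essential component $\cat T_Y$ is always present. Its Hodge-theoretic counterpart is indeed always present: no smooth projective model of $Y$ has a decomposition, with Fourier--Mukai embeddings, into points and curves alone \cite{BB}.

Our main result is that $\cat T_Y$ can disappear completely, for every cubic threefold.

\begin{thm}\label{thm:main}
Let $Y$ be a smooth cubic threefold and let $X$ be its blow-up at four general points. There is a semi-orthogonal decomposition
\begin{equation}\label{eq:new}
\Db(X)=\langle\cat J,\ke_1,\dots,\ke_{12}\rangle,
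\end{equation}
where the $\ke_i$ are exceptional sheaves, with the following properties.

{\rm (i)} The Euler form of $\cat J$ is identically zero, and the Abel--Jacobi map induces an isomorphism $K(\cat J)\cong J(Y)$ between the Grothendieck group of $\cat J$ and the intermediate Jacobian of $Y$.

{\rm (ii)} No non-zero admissible subcategory of $\cat J$ is equivalent, as a triangulated category, to an admissible subcategory of $\cat T_Y$.

{\rm (iii)} No non-zero admissible subcategory of $\cat J$ or of $\cat T_Y$ is equivalent to an admissible subcategory of the derived category of a point or of a smooth projective curve.
\end{thm}

The blow-up formula decomposes the same category $\Db(X)$ into $\cat T_Y$ and ten exceptional objects. Refine this decomposition and \eqref{eq:new} in any way, and remove from both the components that come from points and curves. By the theorem, the two remaining lists are non-empty and have no member in common. Hence the recipe cannot be repaired by discarding further components, such as phantoms, or by retaining only the fractional Calabi--Yau ones. Any rule which selects components by their equivalence class, discards points, and gives an answer independent of the decomposition must return the empty list for cubic threefolds.

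By (i), the category $\cat J$ has no numerical stability condition, so the reconstruction of $Y$ in \cite{BMMS} has no analogue for it. Still, $\cat J$ remembers the cubic. One might hope to use it in place of $\cat T_Y$ as a birational invariant, but this fails too.

\begin{thm}\label{thm:torelli}
{\rm (i)} Let $\cat J$ and $\cat J'$ be obtained by our construction from cubic threefolds $Y$ and $Y'$. If there is a Fourier--Mukai equivalence $\cat J\cong\cat J'$, then $Y\cong Y'$.

{\rm (ii)} For every $Y$, the categories $\cat J$ obtained by varying the choices in the construction fall into uncountably many Fourier--Mukai equivalence classes.
\end{thm}

The construction can be summarized as follows. We choose a line of $Y$ through each of the four points and a rational quartic through all of them. On $X$ these become disjoint $(-1,-1)$-curves, and so they carry spherical sheaves. Each exceptional divisor, together with the line meeting it, supports an exceptional pair different from the one in the blow-up formula. Pairs of this kind underlie the absorption of nodes of Kuznetsov and Shinder \cite{KS1,KS2}. Their use leaves room for two further exceptional sheaves. One is a twist of the ideal sheaf of the quartic. The other is a line bundle on the strict transform $S$ of the hyperplane section through the four points. The surface $S$ is a blow-up of $\PP^2$ in ten points, as in Krah's example \cite{Krah}, which was our model for seeking a collection of maximal length. We do not use Krah's collection.

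\medskip

Two other predictions relating derived categories to rationality were recently addressed. A counterexample to Kuznetsov's conjecture on cubic fourfolds is claimed in \cite{OAI}, and irrational fourfolds with full exceptional collections are constructed in \cite{LZZ}. These concern whether a good decomposition forces rationality. Theorem \ref{thm:main} concerns the obstruction itself. In contrast with it, the decompositions coming from quantum cohomology do yield birational invariants \cite{KKPY}, and they detect the irrationality of $Y$ on its even cohomology \cite{CCKKM}. Our result shows that a categorical version of those invariants has to single out preferred decompositions, as proposed in \cite{HL}.

We prove nothing about cubic fourfolds, and we do not decide whether $\cat T_Y$ occurs in \emph{some} decomposition of every smooth projective model of $Y$. We also do not know whether Theorem \ref{thm:torelli} holds for arbitrary exact equivalences.

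\medskip

The paper is organized as follows. Section \ref{sec:prelim} contains the facts we need about spherical objects, about $\cat T_Y$, and about rational curves. The exceptional collection is built in Section \ref{sec:coll}, for all del Pezzo threefolds of Picard rank one and degree at most five. Theorems \ref{thm:main} and \ref{thm:torelli} are proved in Sections \ref{sec:main} and \ref{sec:torelli}. In Section \ref{sec:other} we record what the construction gives in degrees other than three.

\bigskip

\noindent{\bf Notation.} We work over $\CC$. Categories and functors are $\CC$-linear, and functors between derived categories are derived. In a decomposition $\langle\cat A,\cat C\rangle$ there are no non-zero morphisms from $\cat C$ to $\cat A$. A sheaf is \emph{acyclic} if all its cohomology groups vanish. Divisor classes and their pull-backs are denoted by the same symbol.

\section{Preliminaries}\label{sec:prelim}

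In this section we recall how a spherical object produces an exceptional pair, and we list the properties of $\cat T_Y$ to be used later. We then show that del Pezzo threefolds contain rational curves with balanced normal bundle.

\subsection{Exceptional and spherical objects}

Let $\cat D$ be an admissible subcategory of the derived category of a smooth projective variety, with Grothendieck group $K(\cat D)$ and Euler form $\chi$. A class $v$ is \emph{numerically trivial} if $\chi(-,v)=0$, and $\kn(\cat D)$ is the quotient of $K(\cat D)$ by these classes. The Gram matrix of an exceptional collection is unitriangular, so its length is at most the rank of $\kn(\cat D)$. When equality holds, we say that it has \emph{maximal length}.

Let $X$ be a smooth projective threefold. An object $P\in\Db(X)$ is \emph{spherical} if $\RHom(P,P)\cong\CC\oplus\CC[-3]$ and $P\otimes\omega_X\cong P$. A \emph{$(-1,-1)$-curve} is a smooth rational curve in $X$ with normal bundle $\ko(-1)^{\oplus2}$. Any line bundle on such a curve is spherical \cite{ST}. The next lemma is well known (compare \cite{KS1}).

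\begin{lem}\label{lem:pair}
Let $A\in\Db(X)$ be exceptional and let $P$ be spherical, with $\RHom(A,P)\cong\CC$. Complete a non-zero morphism $A\to P$ to a triangle $A'\to A\to P$. Then $(A',A)$ is an exceptional pair.
\end{lem}

\begin{proof}
The map $\RHom(A,A)\to\RHom(A,P)$ is an isomorphism, so $\RHom(A,A')=0$. It follows that $\RHom(A',A')\cong\RHom(P,A')[1]$. By Serre duality, $\RHom(P,A)\cong\CC[-3]$, and the map $\Ext^3(P,A)\to\Ext^3(P,P)$ is dual to the isomorphism $\Hom(P,P)\to\Hom(A,P)$. Hence $\RHom(P,A')\cong\CC[-1]$.
\end{proof}

\subsection{The Kuznetsov component}

Let $Y$ be a cubic threefold, let $I\in\cat T_Y$ be the ideal sheaf of a line, and let $\Se$ be the Serre functor of $\cat T_Y$. In $\kn(\cat T_Y)$, put
\[
u:=[I],\qquad u':=[\Se I],\qquad w:=u-u'=-[\Se^2I].
\]

\begin{prop}[\cite{BMMS}]\label{prop:BMMS}
The classes $u,u'$ are a basis of $\kn(\cat T_Y)$. For $v=au+bu'$ one has
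\[
\chi(v,v)=-(a^2+ab+b^2),\qquad\chi(u,v)=-(a+b).
\]
Moreover, $\cat T_Y$ has a bounded $t$-structure whose heart $\cat B$ satisfies the following.

{\rm (i)} If $M,N\in\cat B$, then $\Hom(M,N[p])=0$ for $p\notin\{0,1,2\}$.

{\rm (ii)} The class $au+bu'$ of a non-zero object of $\cat B$ either has $a+b>0$ or is a positive multiple of $w$.

{\rm (iii)} The heart $\cat B$ contains $I$ and a shift $W$ of $\Se^2I$, and $[W]=w$.
\end{prop}

The Euler form is \cite[Prop.~2.7]{BMMS}. Part (i) and the fact that $I\in\cat B$ are \cite[Prop.~3.3]{BMMS}. Part (ii) is \cite[Lemma 3.5]{BMMS}, since the stability function used there takes the values $2i$ on $u$ and $4+2i$ on $u'$. The existence of $W$ follows from \cite[Lemma 4.5]{BMMS}, and the sign of its class is forced by (ii).

\subsection{Rational curves on del Pezzo threefolds}\label{subsec:curves}

From here to the end of Section \ref{sec:coll}, $Y$ is a smooth Fano threefold with $\Pic(Y)=\ZZ H$ and $K_Y=-2H$. We set
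\[
d:=H^3,\qquad n:=d+1 .
\]
Cubic threefolds are the case $d=3$, $n=4$. We refer to \cite[Ch.~3]{IP} for the following facts. One has $1\le d\le5$ and $h^0(\ko_Y(H))=n+1$, and the higher cohomology of $\ko_Y(H)$ vanishes. For $d\ge2$ the system $|H|$ defines a finite morphism, while for $d=1$ it has a single base point. Its general member is smooth, and any smooth member $S_0$ is a del Pezzo surface of degree $d$ with $K_{S_0}=-H$.

A \emph{root} of $S_0$ is a class $\alpha\in\Pic(S_0)$ with $\alpha\cdot H=0$ and $\alpha^2=-2$.

\begin{lem}\label{lem:root}
If $\alpha$ is a root, then $\ko_{S_0}(\alpha)$ is acyclic and $\RG(\ko_{S_0}(\alpha+H))\cong\CC^d$.
\end{lem}

\begin{proof}
Since $H$ is ample, neither $\alpha$ nor $K_{S_0}-\alpha$ is effective, and $\chi(\ko_{S_0}(\alpha))=0$ by Riemann--Roch. This is the first claim. It implies that $\ko_{S_0}(\alpha+H)$ has the same cohomology as its restriction to a smooth anticanonical curve, which is a line bundle of degree $d$ on an elliptic curve.
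\end{proof}

The normal bundle of a smooth rational curve $C\subset Y$ of degree $e=H\cdot C$ has degree $2e-2$. We call $C$ \emph{balanced} if $N_{C/Y}\cong\ko(e-1)^{\oplus2}$. A \emph{line} is a smooth rational curve of degree one.

\begin{prop}\label{prop:balanced}
The threefold $Y$ contains balanced lines and balanced curves of degree $n$.
\end{prop}

\begin{proof}
Let $S_0\in|H|$ be general, and let
\[
\xi\in H^1(S_0,T_{S_0}(-H))\cong H^1(S_0,\Omega_{S_0})\cong\Pic(S_0)\otimes\CC
\]
be the class of the extension $0\to T_{S_0}\to T_Y|_{S_0}\to\ko_{S_0}(H)\to0$.

\smallskip
\noindent{\bf Step 1.} \emph{A smooth rational curve $C\subset S_0$ is balanced if and only if $\xi\cdot C\ne0$.}
If $C$ has degree $e$, its normal bundle sequence is
\[
0\to N_{C/S_0}\cong\ko(e-2)\to N_{C/Y}\to\ko(e)\to0,
\]
and $C$ is balanced exactly when this does not split. The extension class is the image of $\xi$ under the map $T_{S_0}\otimes\omega_{S_0}\to N_{C/S_0}\otimes\omega_{S_0}$. Up to sign, this map is the restriction of forms $\Omega_{S_0}\to\omega_C$. The claim follows.

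\smallskip
\noindent{\bf Step 2.} \emph{All lines in $S_0$ are balanced.}
A line is balanced if and only if it is free. Lines form a bounded family, so the non-free ones lie in a finite union of irreducible surfaces $D_j\subset Y$ \cite[II.3.10, II.3.11]{Kollar}. If the image of $D_j$ under $|H|$ is a surface, then $D_j\cap S_0$ is irreducible by Bertini's theorem. Otherwise $d=1$, and $D_j\cap S_0$ is a union of curves $S_0\cap S_1$ with $S_1\in|H|$. These have degree one, so they are irreducible. As $\Pic(Y)=\ZZ H$, in both cases each component of $D_j\cap S_0$ has class proportional to $H$ in $\Pic(S_0)\otimes\QQ$. A line in $S_0$ has self-intersection $-1$, so it is not such a component.

\smallskip
\noindent{\bf Step 3.} Since $S_0$ contains lines, the first two steps give $\xi\neq0$. Write $S_0$ as a blow-up of $\PP^2$, with line class $h$ and exceptional classes $e_i$. For $d=1,\dots,5$, let $c$ be respectively
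\[
h-e_1,\qquad h,\qquad 2h-e_1-e_2,\qquad 2h-e_1,\qquad 2h .
\]
This is the class of a smooth rational curve of degree $n$, with $c^2=d-1$. The same holds for its translates under the Weyl group, which permutes the presentations of $S_0$ as a blow-up. The class $c$ is neither proportional nor orthogonal to $H$. The Weyl group has type $E_8,E_7,E_6,D_5$ or $A_4$, so $H^\perp\otimes\CC$ is a non-trivial irreducible representation. Hence the orbit of $c$ spans $\Pic(S_0)\otimes\CC$, and one of its members pairs non-trivially with $\xi$. We conclude by Step 1.
\end{proof}

\section{An exceptional collection}\label{sec:coll}

In this section we construct an exceptional collection of maximal length on the blow-up of $Y$ at $n$ general points, and we compute the Grothendieck group of its orthogonal.

\subsection{The choice of points and curves}

\begin{definition}\label{def:conf}
A \emph{configuration} on $Y$ consists of distinct points $p_1,\dots,p_n$, balanced lines $l_i\ni p_i$, and a balanced curve $C$ of degree $n$ through all the $p_i$, such that:

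(a) the $p_i$ lie on a unique member $S_0$ of $|H|$, and $S_0$ is smooth;

(b) none of the curves $l_1,\dots,l_n,C$ is contained in $S_0$;

(c) for each root $\gamma$, no member of $|\gamma+H|$ on $S_0$ contains all the $p_i$;

(d) the lines $l_i$ are pairwise disjoint;

(e) for each $i$, the strict transforms of $l_i$ and $C$ in the blow-up of $Y$ at $p_i$ are disjoint.
\end{definition}

\begin{prop}\label{prop:conf}
A general point of $Y^n$ extends to a configuration.
\end{prop}

\begin{proof}
Let $\ku$ parametrize balanced curves $C$ of degree $n$ with $n$ distinct ordered points $p_i\in C$, and let $\kl$ parametrize balanced lines with one point. Both are non-empty by Proposition \ref{prop:balanced}, and smooth because the normal bundles have no $H^1$. The evaluation
\[
H^0(C,N_{C/Y})\to\textstyle\bigoplus_iN_{C/Y}|_{p_i}
\]
is bijective, so $\ku\to Y^n$ is \'etale. For the same reason $\kl\to Y$ is \'etale. Therefore $\kv:=\ku\times_{Y^n}\kl^n$ is non-empty and \'etale over $Y^n$. It is enough to show that each condition fails only on a nowhere dense constructible subset of $\kv$.

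Since $\dim|H|=n$, a general $n$-tuple satisfies (a). Fix a smooth $S_0$. It contains finitely many lines. Its smooth rational curves of degree $n$ belong to finitely many linear systems, each of dimension $n-1$. By Lemma \ref{lem:root}, the finitely many systems $|\gamma+H|$ have dimension $n-2$. Hence (b) and (c) hold as soon as $(p_1,\dots,p_n)$ is general in $S_0^n$.

For the last two conditions, recall that a general deformation of a free rational curve avoids any given subset of codimension two \cite[II.3.7]{Kollar}. Fixing $l_i$ and deforming $l_j$, we see that (d) holds on a dense open subset of $\kl^n$. Now fix $(l_i,p_i)\in\kl$. The strict transform of $C$ in the blow-up at $p_i$ has normal bundle $\ko(n-2)^{\oplus2}$, so it is free, and its small deformations are strict transforms of balanced curves through $p_i$. Thus (e) holds, for this $i$, on a dense subset of every fibre of $\ku\times_Y\kl\to\kl$. As $\kv$ is \'etale over both $\kl^n$ and $\ku\times_Y\kl$, we are done.
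\end{proof}

Fix a configuration. Let $\sigma\colon X\to Y$ be the blow-up at the $p_i$, with exceptional divisors $E_i\cong\PP^2$, and let $j\colon S\hookrightarrow X$ be the strict transform of $S_0$. From now on $l_i$ and $C$ denote the strict transforms of the curves. We have
\begin{equation}\label{eq:classes}
S=H-\textstyle\sum_iE_i,\qquad K_X=-2S,\qquad \ko_S(S)\cong\omega_S^{-1},\qquad\ko_{E_i}(S)\cong\ko_{\PP^2}(1).
\end{equation}

\begin{lem}\label{lem:geom}
{\rm (i)} The curves $l_1,\dots,l_n,C$ are pairwise disjoint $(-1,-1)$-curves, and they are disjoint from $S$. Both $l_i$ and $C$ meet $E_i$ transversally in one point, and $l_i\cap E_k=\emptyset$ for $k\ne i$.

{\rm (ii)} One has $\RG(\ko_X(S))\cong\CC$. The sheaves $\ko_X(-S)$ and $\ko_S(S)$ are acyclic.

{\rm (iii)} For each root $\alpha$ of $S_0$, the sheaves $\ko_S(\alpha)$ and $\ko_S(\alpha-S)$ are acyclic, and $\RG(\ko_S(\alpha+S))\cong\CC[-1]$.
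\end{lem}

\begin{proof}
(i) Blowing up a point $p$ of a smooth curve twists its normal bundle by $\ko(-p)$, so we obtain $(-1,-1)$-curves. They satisfy $S\cdot l_i=S\cdot C=0$ and are not contained in $S$, so they do not meet it. The rest follows from (d), (e) and the smoothness of the original curves.

(ii) By (a), the $p_i$ impose independent conditions on $|H|$, which gives $\RG(\ko_X(S))\cong\CC$. Since also $\RG(\ko_X)\cong\RG(\ko_S)\cong\CC$, the other claims follow from the ideal sequence of $S$ and its twist by $\ko_X(S)$.

(iii) The surface $S$ is the blow-up of $S_0$ at the $p_i$, so $\ko_S(\pm\alpha)$ is acyclic by Lemma \ref{lem:root}. By \eqref{eq:classes} and Serre duality, so is $\ko_S(\alpha-S)$. Finally, $\RG(\ko_S(\alpha+S))$ is computed by the evaluation map $H^0(\ko_{S_0}(\alpha+H))\cong\CC^d\to\CC^{d+1}$ at the $p_i$, which is injective by (c).
\end{proof}

\subsection{The collection}

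For a root $\alpha$ of $S_0$, set
\[
G_\alpha:=j_*\ko_S(\alpha).
\]
Let $I_C\subset\ko_X$ be the ideal sheaf of $C$, and let $Z_i:=E_i\cup l_i$, with its reduced structure.

\begin{thm}\label{thm:coll}
For each root $\alpha$, the $2n+4$ sheaves
\begin{equation}\label{eq:coll}
G_\alpha,\quad I_C(S),\quad \ko_X,\quad \ko_{Z_1},\ \ko_{E_1},\quad\dots,\quad \ko_{Z_n},\ \ko_{E_n},\quad \ko_X(S)
\end{equation}
form an exceptional collection in $\Db(X)$.
\end{thm}

\begin{proof}
We use two standard formulas for sheaves on a divisor. For $F\in\Db(X)$,
\begin{equation}\label{eq:E}
\RHom(\ko_{E_i},F)\cong\RG\bigl(E_i,F|_{E_i}\otimes\ko_{\PP^2}(-1)\bigr)[-1].
\end{equation}
For roots $\alpha$ and $\beta$, there is an exact triangle
\begin{equation}\label{eq:G}
\RG(\ko_S(\beta-\alpha))\to\RHom(G_\alpha,G_\beta)\to\RG(\ko_S(\beta-\alpha+S))[-1].
\end{equation}

\smallskip
\noindent{\bf Step 1.} (The sheaves are exceptional) This is clear for the line bundles. For $G_\alpha$ it follows from \eqref{eq:G} and Lemma \ref{lem:geom} (ii). As $\ko_X(S)$ is trivial on $C$, we have an exact sequence
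\begin{equation}\label{eq:IC}
0\to I_C(S)\to\ko_X(S)\to\ko_C\to0,
\end{equation}
and $(I_C(S),\ko_X(S))$ is an exceptional pair by Lemma \ref{lem:pair}. By \eqref{eq:E} and transversality, $\RHom(\ko_{E_i},\ko_{l_i}(-1))\cong\CC[-1]$. The non-split extension is
\begin{equation}\label{eq:Z}
0\to\ko_{l_i}(-1)\to\ko_{Z_i}\to\ko_{E_i}\to0 .
\end{equation}
Lemma \ref{lem:pair}, with $P=\ko_{l_i}(-1)[1]$, shows that $(\ko_{Z_i},\ko_{E_i})$ is an exceptional pair.

It remains to prove the other vanishings $\RHom(F',F)=0$, for $F$ preceding $F'$ in \eqref{eq:coll}. By \eqref{eq:Z}, we may replace $\ko_{Z_i}$ by $\ko_{l_i}(-1)$ in doing so.

\smallskip
\noindent{\bf Step 2.} (Morphisms from $\ko_X(S)$) The case $F=I_C(S)$ was treated in Step 1. In the other cases we need the acyclicity of
\[
\ko_S(\alpha-S),\qquad\ko_X(-S),\qquad\ko_{l_i}(-1),\qquad\ko_{E_i}(-S)\cong\ko_{\PP^2}(-1).
\]
The first two are acyclic by Lemma \ref{lem:geom}, and the last two clearly are.

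\smallskip
\noindent{\bf Step 3.} (Morphisms from $\ko_{E_i}$ and $\ko_{l_i}(-1)$) The $Z_i$ are pairwise disjoint, so we only have to consider $F=G_\alpha$, $I_C(S)$ and $\ko_X$. Both $S$ and $C$ are transversal to $E_i$. Hence the derived restrictions of these three sheaves to $E_i$ are
\[
\ko_{S\cap E_i},\qquad I_q\otimes\ko_{\PP^2}(1),\qquad\ko_{\PP^2},
\]
where $S\cap E_i$ is a line and $I_q$ is the ideal sheaf of the point $q=C\cap E_i$. Each becomes acyclic after twisting by $\ko_{\PP^2}(-1)$, so $\RHom(\ko_{E_i},F)=0$ by \eqref{eq:E}.

In a neighbourhood of $l_i$, the sheaf $F$ is either zero or trivial of rank one. Thus $\RHom(F,\ko_{l_i}(-1))=0$. Since $\omega_X$ is trivial on $l_i$, Serre duality gives $\RHom(\ko_{l_i}(-1),F)=0$.

\smallskip
\noindent{\bf Step 4.} (Morphisms from $\ko_X$ and $I_C(S)$) The cohomology of $\ko_X(S)$ is spanned by the equation of $S$, which does not vanish on $C$. So $I_C(S)$ is acyclic by \eqref{eq:IC}. The sheaf $G_\alpha$ is acyclic by Lemma \ref{lem:geom} (iii). Finally, $I_C(S)$ coincides with $\ko_X(S)$ near $S$, and so
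\[
\RHom(I_C(S),G_\alpha)\cong\RG(\ko_S(\alpha-S))=0.\qedhere
\]
\end{proof}

\subsection{The orthogonal}

Let $\cat J\subset\Db(X)$ be the right orthogonal of the collection \eqref{eq:coll}. It is an admissible subcategory, which depends on the configuration and on $\alpha$.

\begin{prop}\label{prop:K}
The subgroup $K(\cat J)\subset K(X)$ consists exactly of the numerically trivial classes. In particular, the Euler form of $\cat J$ is zero. The Abel--Jacobi map induces an isomorphism
\[
\aj\colon K(\cat J)\xrightarrow{\ \sim\ }J(Y).
\]
\end{prop}

\begin{proof}
The even cohomology of $X$ has rank $2+2(n+1)=2n+4$. Hence the classes of the collection form a basis of $\kn(X)\otimes\QQ$, and every class in $K(\cat J)$ is numerically trivial. The converse follows from the decomposition $K(X)=K(\cat J)\oplus\ZZ^{2n+4}$, because the second summand injects into $\kn(X)$.

Let $F^\bullet$ be the filtration of $K(X)$ by codimension of support. Then $F^1/F^2\cong\Pic(X)$ and $F^2/F^3\cong\CH^2(X)$ \cite[Ex.~15.3.6]{Fulton}. Since $X$ is rationally connected, $F^3\cong\ZZ$ is generated by a skyscraper sheaf. The integral cohomology of $X$ is torsion-free, so a numerically trivial class lies in $F^2$ and defines a homologically trivial $1$-cycle. Conversely, such a cycle has a unique lift to $F^2$ with Euler characteristic zero, and this lift is numerically trivial. Thus $K(\cat J)\cong\CH^2(X)_{\hom}$.

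For a rationally connected threefold, the Abel--Jacobi map $\CH^2(X)_{\hom}\to J(X)$ is an isomorphism \cite{BS,Murre}. Finally, $\sigma_*$ identifies $J(X)$ with $J(Y)$.
\end{proof}

The surface $S$ also provides explicit objects of $\cat J$.

\begin{prop}\label{prop:rigid}
Let $\beta$ be a root of $S_0$ such that $\gamma:=\beta-\alpha$ is also a root. Then there is an object $P\in\cat J$ with
\[
\RHom(P,P)\cong\CC\oplus\CC[-3],
\]
such that $\aj([P])$ is the Abel--Jacobi image of $\gamma$, viewed as a $1$-cycle on $Y$.
\end{prop}

\begin{proof}
Apply \eqref{eq:G} and Lemma \ref{lem:geom} (iii) to the roots $\pm\gamma$. This gives
\[
\RHom(G_\alpha,G_\beta)\cong\CC[-2]\cong\RHom(G_\beta,G_\alpha).
\]
Let $P$ be the cone of a non-zero morphism $G_\alpha[-2]\to G_\beta$. Then $\RHom(G_\alpha,P)=0$. By Theorem \ref{thm:coll}, both $G_\alpha$ and $G_\beta$ are right orthogonal to the other members of \eqref{eq:coll}, so $P\in\cat J$. Moreover,
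\[
\RHom(P,P)\cong\RHom(G_\beta,P)\cong\cone(\CC[-4]\to\CC)\cong\CC\oplus\CC[-3].
\]
The image of $[P]=[G_\beta]-[G_\alpha]$ in $F^2/F^3$ is $j_*\gamma$, which proves the last claim.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $Y$ be a cubic threefold. The decomposition \eqref{eq:new} and part (i) of Theorem \ref{thm:main} follow from Proposition \ref{prop:conf}, Theorem \ref{thm:coll} and Proposition \ref{prop:K}. The Euler form vanishes on every subcategory of $\cat J$, so part (ii) is a consequence of the next result.

\begin{prop}\label{prop:nophantom}
An admissible subcategory $\cat A\subset\cat T_Y$ with zero Euler form is zero.
\end{prop}

\begin{proof}
Write $\cat T_Y=\langle\cat A,\cat C\rangle$. Since $\chi(\cat A,\cat A)=\chi(\cat C,\cat A)=0$, every object of $\cat A$ has class zero in $\kn(\cat T_Y)$. We use the notation of Proposition \ref{prop:BMMS}, and we write $\kh^i$ for cohomology with respect to $\cat B$.

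\smallskip
\noindent{\bf Step 1.} For $A\in\cat A$ and $M\in\cat C$, consider, as in \cite{BMMS}, the spectral sequence
\[
E_2^{p,q}=\bigoplus_i\Hom(\kh^i(M),\kh^{i+q}(A)[p])\Longrightarrow\Hom(M,A[p+q])=0 .
\]
It is concentrated in the columns $p=0,1,2$, so $E_2^{1,q}=E_\infty^{1,q}=0$. Therefore
\begin{equation}\label{eq:pos}
\chi(\kh^i(M),\kh^k(A))\ge0\qquad\text{for all }i,k .
\end{equation}
On the other hand, $\chi(N,N)<0$ for each non-zero $N\in\cat B$. Hence
\begin{equation}\label{eq:common}
\kh^i(M)\cong\kh^k(A)\quad\text{implies}\quad\kh^k(A)=0 .
\end{equation}

\smallskip
\noindent{\bf Step 2.} We claim that $W\in\cat C$. Take the triangle $M\to W\to A$ with $M\in\cat C$ and $A\in\cat A$. For $k\ne-1,0$ we have $\kh^k(A)\cong\kh^{k+1}(M)$, so $\kh^k(A)=0$ by \eqref{eq:common}. What remains of the long exact sequence is
\[
0\to\kh^{-1}(A)\to\kh^0(M)\to W\to\kh^0(A)\to\kh^1(M)\to0 .
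\]
By Proposition \ref{prop:BMMS} (ii), the class $w$ is not the sum of the classes of two non-zero objects of $\cat B$. So $W$ is a simple object, and one of the two arrows adjacent to it is zero. By \eqref{eq:common}, one of $\kh^{-1}(A)$ and $\kh^0(A)$ vanishes. Thus $A$ is a shift of an object of $\cat B$ of numerical class zero. This forces $A=0$, as claimed.

The same argument applies to the decomposition $\cat T_Y=\langle\Se^2\cat A,\Se^2\cat C\rangle$ and gives $W\in\Se^2\cat C$. Since $W$ is a shift of $\Se^2I$, we get $I\in\cat C$ as well.

\smallskip
\noindent{\bf Step 3.} Suppose that some object of $\cat A$ has a non-zero cohomology object, and let $v=au+bu'$ be the class of the latter. By \eqref{eq:pos} with $M=I$, we have $-(a+b)=\chi(u,v)\ge0$. Hence $v=mw$ with $m>0$. By \eqref{eq:pos} with $M=W$, we have $-m=\chi(w,v)\ge0$, which is absurd.
\end{proof}

We turn to part (iii). A non-zero admissible subcategory of the derived category of a point or of a connected curve is itself equivalent to the derived category of a point or of a curve. This is elementary for $\PP^1$, and for positive genus it is \cite{Okawa}. In such a category a skyscraper sheaf has a numerically non-trivial class $v$ with $\chi(v,v)\ge0$. There is no such class in $\cat J$, by Proposition \ref{prop:K}, nor in $\cat T_Y$, by Proposition \ref{prop:BMMS}. The proof of Theorem \ref{thm:main} is complete.

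\section{Proof of Theorem \ref{thm:torelli}}\label{sec:torelli}

Let $\cat J\subset\Db(X)$ and $\cat J'\subset\Db(X')$ be constructed from cubic threefolds $Y$ and $Y'$. An equivalence $U\colon\cat J\to\cat J'$ is of \emph{Fourier--Mukai type} if the composite
\[
\Phi\colon\Db(X)\to\cat J\xrightarrow{\ U\ }\cat J'\hookrightarrow\Db(X')
\]
is given by a kernel $\kk\in\Db(X\times X')$. Here the first arrow is the left adjoint of the inclusion. We first describe the action of $U$ on intermediate Jacobians. We then distinguish our categories by the classes of their rigid objects.

\subsection{The action on the intermediate Jacobian}

The following argument is standard (compare \cite{BB,Perry}).

\begin{lem}\label{lem:FM}
A Fourier--Mukai equivalence $U\colon\cat J\to\cat J'$ induces an isomorphism of principally polarized abelian varieties $f\colon J(Y)\to J(Y')$. For each $P\in\cat J$, the point $\aj([U(P)])-f(\aj([P]))$ is torsion.
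\end{lem}

\begin{proof}
Let $z\in\CH^3(X\times X')\otimes\QQ$ be the codimension three part of $\ch(\kk)\td(X)$. It induces a morphism of Hodge structures $f\colon H^3(X,\QQ)\to H^3(X',\QQ)$. The cohomology of $X$ and of $X'$ is torsion-free, and its odd part lies in degree three. Hence the Chern character identifies the odd topological $K$-group with $H^3(-,\ZZ)$. By the topological Riemann--Roch theorem, $f$ is the action of $\kk$ on these groups, so it is integral. We also write $f$ for the induced homomorphism of intermediate Jacobians.

The Chern character of a class in $K(\cat J)$ is the associated $1$-cycle. By Grothendieck--Riemann--Roch, $U$ acts on $K(\cat J)\otimes\QQ\cong J(Y)\otimes\QQ$ through the correspondence $z$, that is, through $f$. This proves the last assertion.

The right adjoint $\Psi$ of $\Phi$ has kernel $\kk^\vee\otimes\omega_X[3]$. Its Chern character has the same component in $H^3(X)\otimes H^3(X')$ as that of $\kk$. So the induced map $g\colon H^3(X',\QQ)\to H^3(X,\QQ)$ is adjoint to $f$ for the intersection forms. As $\Psi\circ\Phi$ is the identity on $\cat J$, the map $g\circ f$ is the identity on $J(Y)\otimes\QQ$, and hence on $H^3(X,\QQ)$. Therefore $f$ is an isometric embedding between unimodular lattices of rank ten, and so it is an isometry.
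\end{proof}

Part (i) of Theorem \ref{thm:torelli} follows from Lemma \ref{lem:FM} and the Torelli theorem for cubic threefolds \cite{CG}.

\subsection{Rigid objects}

Call $P\in\Db(X)$ \emph{rigid} if $\Hom(P,P)=\CC$ and $\Ext^i(P,P)=0$ for $i<0$ and for $i=1$.

\begin{lem}\label{lem:countable}
The category $\Db(X)$ has only countably many rigid objects, up to isomorphism.
\end{lem}

\begin{proof}
Choose a model $X_k$ of $X$ over a countable algebraically closed field $k\subset\CC$. Simple complexes on $X_k$ without negative self-extensions are parametrized by an algebraic space locally of finite type over $k$, whose tangent space at $P$ is $\Ext^1(P,P)$ \cite{Inaba,Lieblich}. A rigid object is an isolated point of the base change of this space to $\CC$, so it is defined over $k$. There are only countably many isomorphism classes of objects in $\Db(X_k)$.
\end{proof}

Fix $Y$. For each category $\cat J$ constructed from it, let $\Sigma(\cat J)\subset J(Y)$ be the set of all points
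\[
f(\aj([P]))+t,
\]
where $P\in\cat J$ is rigid, $f$ is an automorphism of the polarized abelian variety $J(Y)$, and $t$ is torsion. This set is countable by Lemma \ref{lem:countable}. By Lemma \ref{lem:FM}, it depends only on the Fourier--Mukai equivalence class of $\cat J$. So it suffices to prove that the union of all the sets $\Sigma(\cat J)$ is uncountable.

Let $F(Y)$ be the Fano surface of lines, which is irreducible \cite{CG}. Two skew lines span a hyperplane, and each smooth cubic surface contains two skew lines. Hence a general pair $(m,m')\in F(Y)\times F(Y)$ spans a general hyperplane section $S_0$. By Proposition \ref{prop:conf}, this $S_0$ occurs in a configuration. The class $\gamma=m-m'$ is a root. Choose a root $\alpha$ with $\alpha\cdot\gamma=1$, so that $\beta=\alpha+\gamma$ is a root too, and let $\cat J$ be defined by this configuration and $\alpha$. By Proposition \ref{prop:rigid}, the Abel--Jacobi image of $m-m'$ belongs to $\Sigma(\cat J)$.

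The morphism $F(Y)\times F(Y)\to J(Y)$ sending $(m,m')$ to $m-m'$ maps onto a theta divisor \cite{CG}. In particular, it takes uncountably many values on any dense open subset. This proves part (ii) of Theorem \ref{thm:torelli}.

\section{Other del Pezzo threefolds}\label{sec:other}

Section \ref{sec:coll} applies to every $Y$ as in Section \ref{subsec:curves}. Define $\cat T_Y:=\langle\ko_Y,\ko_Y(H)\rangle^\perp$ as before.

\begin{prop}\label{prop:other}
Let $Y$ be a smooth Fano threefold of Picard rank one, index two and degree $d$. Its blow-up at $d+1$ general points has an exceptional collection of maximal length $2d+6$. The orthogonal $\cat J$ is non-zero, $K(\cat J)\cong J(Y)$, and there is no fully faithful exact functor $\cat T_Y\to\cat J$.
\end{prop}

\begin{proof}
The collection is given by Proposition \ref{prop:conf} and Theorem \ref{thm:coll}, and the Grothendieck group by Proposition \ref{prop:K}. The root system of $S_0$ contains one of type $A_2$, so Proposition \ref{prop:rigid} provides a non-zero object of $\cat J$. Finally, $\kn(\cat T_Y)$ has rank two, so the Euler form of $\cat T_Y$ is not zero, whereas that of $\cat J$ is.
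\end{proof}

\begin{remark}
For $d=1$ and $d=2$, the proposition shows that the Kuznetsov components of Veronese double cones and of quartic double solids can be lost in the same way as that of the cubic. For $d=4$, the category $\cat T_Y$ is the derived category of a curve of genus two \cite{BO}, and it is traded for a category whose Grothendieck group is the Jacobian of that curve. For $d=5$, the intermediate Jacobian is trivial and $\cat J$ is a phantom.
\end{remark}

\end{document}
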